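# Halving the rank of a synchronizing automaton: a $(7/48+o(1))\,n^3$ bound for the Černý problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every fixed $\varepsilon>0$, every synchronizing automaton with $n$ states has a word of rank at most $(\frac12+\varepsilon)n$ and length $O(n^{14/5}\log^3 n)$. It follows that every such automaton has a reset word of length at most $(\frac7{48}+o(1))n^3$. This lowers the leading coefficient in the general bound for the Černý problem from $0.1653\ldots$ to $0.1458\ldots$. We also prove a subcubic bound, $O(n^{14/5}\log^{2/5}n)$, for all synchronizing automata whose permutation letters generate a transitive group. The main tool is a measure on the states, obtained from an entropy estimate and a fixed-point argument, that is almost invariant under all short words simultaneously.

## 1. Introduction

An *automaton* consists of a set $Q$ of $n\ge2$ states and a finite alphabet whose letters act as maps $Q\to Q$. The *rank* of a word $v$ is $\operatorname{rk}(v)=|Qv|$. The automaton is *synchronizing* if it has a word of rank one, called a *reset word*. Its *reset threshold* is the minimum length of a reset word. The Černý conjecture states that the reset threshold is at most $(n-1)^2$, the value attained by the examples in [4].

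### Previous results

Pin [12] and Frankl [7] proved the upper bound $(n^3-n)/6$. Szykuła [15] lowered the leading coefficient to about $0.1664$. Shitov [14] lowered it to
$$\frac7{48}+\frac{15625}{798768}\approx0.1654,$$
which is still the best known value [13, 16].

In 2011 Trahtman [17] announced the coefficient $7/48$. His plan was to reach rank $n/2$ quickly by avoiding single states, and then to apply the Pin–Frankl bound. His lemma on avoiding words turned out to be false [8]. The coefficient $7/48$ has since been known only conditionally: it follows from the open conjecture that every state can be avoided by a word of linear length [16]. To my knowledge, no subcubic bound was known even for reaching rank $0.99n$.

More is known under reachability hypotheses. For completely reachable automata, Bondar, Casas and Volkov [3] obtained the coefficient $7/48$, and Ferens and Szykuła [6] proved a quadratic bound. The latter paper also derives a bound $o(n^3)$ when all subsets of size at least $n-\omega(1)$ are reachable.

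Another much-studied class consists of the automata whose permutation letters generate a transitive group. Dubuc [5] proved the Černý conjecture when one letter is a cycle on all states. Zhu [18] proved the bound $2n^2-7n+7$ when every letter has rank at least $n-1$. For the whole class there are bounds in terms of the diameter of the Cayley digraph of the group [1, Section 9], but I know of no earlier subcubic bound in terms of $n$.

### New results

The first two theorems assume nothing beyond synchronization. All constants are independent of the alphabet.

**Theorem 1.** For every $\varepsilon>0$, every synchronizing automaton with $n$ states has a word of rank at most $(\frac12+\varepsilon)n$ and length $O_\varepsilon(n^{14/5}\log^3n)$.

**Theorem 2.** Every synchronizing automaton with $n$ states has reset threshold at most $\left(\frac7{48}+o(1)\right)n^3$.

**Theorem 3.** If the permutation letters of a synchronizing automaton with $n$ states generate a transitive group, then its reset threshold is $O(n^{14/5}\log^{2/5}n)$. The other letters may have any rank.

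These results do not settle the Černý conjecture or the conjecture on avoiding words, and the general bound remains cubic.

### Method

In Section 3 we construct a random word $W$ and a measure on $Q$ such that no short word changes the measures of the kernel classes of $W$ by much.

If no short word halves the rank, many of these classes are singletons. We then find a state $p$ whose mass is almost constant under all short words. It follows that a trajectory passing through $p$ cannot merge with another for a long time. Linear algebra now lets us accumulate many kernel classes that are missed by an image of nearly minimum size. A counting argument shows that there cannot be so many.

The use of singleton classes above rank $n/2$ comes from Trahtman [17] and Szykuła [15]. Stationary distributions of random words were used for synchronization by Berlinkov and Szykuła [2].

## 2. Preliminaries

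For $S\subseteq Q$, write $Sv^{-1}=\{q:qv\in S\}$. The *classes* of a word $v$ are the nonempty sets $qv^{-1}$. They partition $Q$ into $\operatorname{rk}(v)$ parts.

For $x\in\mathbb R^Q$, put $x(S)=\sum_{q\in S}x(q)$. Words act linearly on $\mathbb R^Q$ by
$$xv(q)=x(qv^{-1}).$$
This action preserves $x(Q)$ and does not increase the $\ell^1$ norm. For real numbers we write $c_+=\max(c,0)$, and for $b,c\ge0$ we write
$$h(b,c)=(\sqrt b-\sqrt c)^2 .$$

In a strongly connected automaton we fix, for all $p,q\in Q$, a word $s_{pq}$ of length less than $n$ that maps $p$ to $q$.

We use the following theorem.

**Pin–Frankl bound** [7, 12]. In a synchronizing automaton, for every $S\subseteq Q$ with $|S|\ge2$ there is a word $v$ of length at most $\binom{n-|S|+2}{2}$ with $|Sv|<|S|$.

The next lemma is the standard ascending-chain argument; compare [10, 15].

**Lemma 4.** Let the automaton be strongly connected and synchronizing. Let $Z\subseteq Q$ be nonempty, let $K\subsetneq Q$, and let $c>0$. Then some word $v$ of length less than $n$ satisfies $|Z\cap Kv^{-1}|\ne c$.

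*Proof.* Let $z$ be the indicator vector of $Z$, and let $V_i$ be the span of the vectors $zv$ with $|v|\le i$. Once two consecutive spaces $V_i$ coincide, all later ones do. Hence $V_{n-1}$ contains every $zv$.

If the lemma fails, the functional $x\mapsto |Z|\,x(K)-c\,x(Q)$ vanishes on $V_{n-1}$. But there is a reset word $v$ whose image lies outside $K$, and the functional takes the value $-c|Z|$ at $zv$. ∎

## 3. An almost invariant measure

For a probability distribution $D$ on words, $W_i$ denotes the concatenation of $i$ independent words with distribution $D$.

**Proposition 5.** Let the automaton be strongly connected, with $n\ge3$, and let $T$ be a positive integer. There are a finitely supported distribution $D$ and a positive probability vector $\alpha$ on $Q$ with the following properties.

**(a)** $\mathbb E|W_i|\le2ni$ for all $i$.

**(b)** $|\Pr[pW_i=q]-\alpha(q)|\le e^{-i/(2n)}$ for all $p,q,i$.

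**(c)** For every word $v$,
$$\Delta(v):=\frac1T\sum_{i=0}^{2T-1}\mathbb E\sum_{K\text{ a class of }W_i}h\big(\alpha v(K),\alpha(K)\big)\ \le\ \frac{(|v|+2n)\ln n}{nT}.$$

*Proof.* Let $D_0$ be the distribution of $s_{pq}$ for a uniformly random pair $(p,q)$. Let $\Omega$ be the finite set of words of length at most $4nT$. Let $\mathcal D\subseteq\mathbb R^\Omega$ be the set of probability distributions $D$ that satisfy $D\ge D_0/2$ and have mean word length at most $2n$. This set is nonempty, compact and convex, and (a) holds throughout it.

For $D\in\mathcal D$, the stochastic matrix $P(p,q)=\Pr_{v\sim D}[pv=q]$ has all entries at least $1/(2n^2)$. It therefore contracts the $\ell^1$ norm of zero-sum vectors by the factor $1-1/(2n)$. So it has a unique stationary distribution $\alpha=\alpha_D$, which is positive and satisfies (b).

By (b), $\alpha_D$ is a uniform limit of polynomials in $D$. Thus $\alpha_D$ is continuous in $D$, and so is the quantity $\Delta_D(v)$ defined in (c).

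*The average of $\Delta_D$ is small.* Let $H$ denote Shannon entropy with natural logarithms. For probability vectors $x,y$, Jensen's inequality gives the standard estimate
$$\mathrm{KL}(x\|y)\ge-2\ln\sum_q\sqrt{x(q)y(q)}\ge\sum_q h(x(q),y(q)).$$
Fix a word $W$ and let $v\sim D$. By stationarity, $\mathbb E_v\,\alpha vW=\alpha W$. Hence
$$H(\alpha W)-\mathbb E_vH(\alpha vW)=\mathbb E_v\,\mathrm{KL}(\alpha vW\,\|\,\alpha W)\ge\mathbb E_v\sum_{K\text{ a class of }W}h(\alpha v(K),\alpha(K)).$$
Take $W=W_i$, independent of $v$. Then $vW_i$ has the distribution of $W_{i+1}$, so the expected left-hand sides telescope over $i$. Since entropy lies between $0$ and $\ln n$, we obtain
$$\sum_{v\in\Omega}D(v)\Delta_D(v)\le\frac{\ln n}{T}\qquad\text{for every }D\in\mathcal D. \tag{1}$$

*From the average to every word.* We use the fixed-point argument of Hartman and Stampacchia [9]. Regard $\Delta_D$ as a vector in $\mathbb R^\Omega$, and map $D$ to the point of $\mathcal D$ nearest to $D+\Delta_D$. This map is continuous, so it has a fixed point $D$ by Brouwer's theorem. The nearest-point property gives $\langle\Delta_D,D'-D\rangle\le0$ for every $D'\in\mathcal D$. By (1),
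$$\sum_{v\in\Omega}D'(v)\Delta_D(v)\le\frac{\ln n}{T}\qquad\text{for every }D'\in\mathcal D.$$

Given $v\in\Omega$, put $\theta=n/(|v|+2n)$. Form $D'$ from $D_0/2$ by adding mass $\theta$ at $v$ and mass $\frac12-\theta$ at the empty word. Its mean word length is at most $n/2+n$, so $D'\in\mathcal D$. Since $\Delta_D\ge0$, we get $\theta\Delta_D(v)\le(\ln n)/T$. This is (c).

If $|v|>4nT$, then (c) holds because $\Delta_D(v)\le4$. ∎

## 4. Proof of Theorem 1

Fix $0<\varepsilon<\frac12$. In this section all implied constants depend only on $\varepsilon$. By the Pin–Frankl bound, we may assume that $n$ is sufficiently large.

We may also assume that the automaton is strongly connected. Indeed, the states that are images of reset words form a strongly connected synchronizing subautomaton $C$, which is reachable from every state. Moving the states into $C$ one at a time gives a word of length at most $n^2$ that maps $Q$ into $C$. If $|C|\le n/2$, we are done. Otherwise it suffices to prove the theorem for $C$.

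Put
$$T=\lceil n^{9/5}\ln^3n\rceil,\qquad L=8nT/\varepsilon .$$
Suppose, for a contradiction, that every word of length at most $L$ has rank greater than $(\frac12+\varepsilon)n$. Then every word $v$, of any length, satisfies
$$\operatorname{rk}(v)\ge\left(\tfrac12+\varepsilon\right)n-n|v|/L. \tag{2}$$

We use the further parameters
$$t=\frac{T}{\ln n},\qquad G=n^{1/5},\qquad J=\lceil n^{2/5}\rceil,\qquad \ell=(J+2)n,\qquad\beta=n^{-1/5}\ln n .$$
They satisfy
$$\frac{n^2\ln^2n}{t}\le G,\qquad \sqrt{\frac{\ell}{t}}=o(\beta),\qquad \frac G\beta=o(J),\qquad\frac{\beta n\ell}{t}=o(J). \tag{3}$$

Take $D$ and $\alpha$ from Proposition 5. Put $M=\lceil20n\ln n\rceil$, so that $M\le T$. The letter $m$ always denotes a random word distributed as $W_M$ and independent of everything chosen before it. Thus
$$\mathbb E|m|=O(n^2\ln n),\qquad |\Pr[qm=p]-\alpha(p)|\le n^{-10}\quad\text{for all }p,q. \tag{4}$$

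### Step 1. Many classes are singletons

Define $w\in[0,1]^Q$ as follows. If $\alpha(q)<1/(2n)$, put $w(q)=0$. Otherwise put
$$w(q)=\frac1T\sum_{i=0}^{T-1}\Pr\big[\{q\}\text{ is a class of }W_i\big].$$

For $i<T$ we have $\mathbb E|mW_i|\le4nT$. So (2) gives $\mathbb E\operatorname{rk}(mW_i)\ge(1+\varepsilon)n/2$.

On the other hand, $\operatorname{rk}(mW_i)$ is the number of classes of $W_i$ that meet $Qm$. Condition on $W_i$ and consider the expected contribution of a class $K$.

- If $|K|\ge2$, it is at most $|K|/2$.
- If $K=\{q\}$ and $\alpha(q)<1/(2n)$, it is at most $\frac12+n^{-9}$, by (4) and a union bound.
- For any other singleton, it is at most $\frac12+\frac12$.

Averaging over $i$ gives $(1+\varepsilon)n/2\le n/2+w(Q)/2+n^{-8}$. Hence
$$w(Q)\ge\varepsilon n/2 .$$

We rescale $\alpha$ so that its $w$-weighted average is $1$. Put
$$a=\sum_qw(q)\alpha(q),\qquad r=\frac{w(Q)}a,\qquad\mu=r\alpha .$$
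Since $w(Q)/(2n)\le a\le1$, we have
$$a\ge\frac\varepsilon4,\qquad\frac{\varepsilon n}2\le r\le2n,\qquad\sum_qw(q)(\mu(q)-1)=0. \tag{5}$$

Every word $v$ satisfies the following three inequalities:
$$\sum_qw(q)\,h\big(\mu v(q),\mu(q)\big)\le\frac{2(|v|+2n)}t, \tag{6}$$
$$\mathbb E\sum_qw(q)\,h\big(\mu vm(q),\mu m(q)\big)\le\frac{2(|v|+2n)}t, \tag{7}$$
$$w(Q\setminus Qv)\le\frac{2(|v|+2n)}t. \tag{8}$$

To see this, keep only the singleton classes and the indices $i<T$ in the definition of $\Delta(v)$. This gives
$$\sum_qw(q)\,h(\alpha v(q),\alpha(q))\le\Delta(v).$$
Multiplying by $r\le 2n$ proves (6). If $q\notin Qv$ and $w(q)>0$, then $h(\alpha v(q),\alpha(q))=\alpha(q)\ge1/(2n)$. This proves (8).

For (7), use instead the indices $M+i$ with $i<T$, and write $W_{M+i}$ as $mW_i$. Whenever $\{q\}$ is a class of $W_i$, the set $qm^{-1}$ is either empty or a class of $mW_i$. These sets are disjoint for different $q$. So the left side of (7) is also at most $r\Delta(v)$.

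### Step 2. An image of nearly minimum size

For every $Z\subseteq Q$, (4) gives
$$\Big|\,\mathbb E\sum_{z\in Z}w(zm)-a|Z|\,\Big|\le n^{-8}. \tag{9}$$
Since $0\le w\le1$, we also have
$$w(Zm)\le\sum_{z\in Z}w(zm)\le w(Q)+|Z|-|Zm|. \tag{10}$$

Apply the first inequality of (10) to $Z=Qv$, and use (8) for the word $vm$. Since $w(Q)=ar$, we obtain
$$\operatorname{rk}(v)\ge r-O(G+|v|/t)\qquad\text{for every word }v. \tag{11}$$
The second inequality of (10), together with (9), gives
$$\mathbb E|Zm|-r\le(1-a)(|Z|-r)+n^{-8}. \tag{12}$$

Let $U$ be the concatenation of $\lceil a^{-1}\ln n\rceil$ independent copies of $m$, and put
$$X=QU .$$
Then $\mathbb E|U|/t=O(G)$. Iterating (12) gives $\mathbb E|X|\le r+2$. Combining this with (11), we find that $\mathbb E|X|=r+O(G)$ and that
$$\mathbb E\big(|X|-|Xv|\big)=O\big(G+\mathbb E|v|/t\big) \tag{13}$$
for every random word $v$, even one that depends on $U$.

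We draw two consequences. First, little mass can be accumulated above level $1$:
$$\sum_q(\mu v(q)-1)_+=O(G+|v|/t)\qquad\text{for every word }v. \tag{14}$$
Indeed, let $y=\mathbf 1_Xmv$, where $\mathbf 1_X$ is the indicator vector of $X$. Then $\sum_q(y(q)-1)_+=|X|-|Xmv|$. By (4) and the estimate for $\mathbb E|X|$, the vector $\mathbb Ey$ is within $O(G)$ of $\mu v$ in the $\ell^1$ norm. So (14) follows from (13) and Jensen's inequality.

Second, few states of $X$ have small mass. Applying (4) to the last factor of $U$ gives $\Pr[q\in X]\le n\alpha(q)+n^{-9}$. By (5),
$$\mathbb E\,|\{x\in X:\mu(x)<\beta\}|=O(\beta n). \tag{15}$$

### Step 3. A state of almost constant mass

By (5), and by (14) for the empty word,
$$\sum_qw(q)|\mu(q)-1|=2\sum_qw(q)(\mu(q)-1)_+=O(G).$$
The states with $w(q)\ge\varepsilon/4$ have total $w$-weight at least $\varepsilon n/4$. One of them, which we call $p$, therefore satisfies $|\mu(p)-1|=O(G/n)=o(\beta)$.

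For $|v|\le\ell$, inequality (6) gives $h(\mu v(p),\mu(p))=O(\ell/t)$. By (3), it follows that
$$|\mu v(p)-1|\le\beta/2\qquad\text{whenever }|v|\le\ell. \tag{16}$$
In particular, we can put almost a unit of mass on any prescribed state:
$$\mu s_{px}(x)\ge\mu(p)\ge1-\beta/2\qquad\text{for all }x\in Q. \tag{17}$$

**Lemma 6.** If $|uu'|\le Jn$, then $pu^{-1}$ is a class of $uu'$.

*Proof.* The set $Y=pu^{-1}$ is nonempty by (16), and $uu'$ maps it to the single state $q=pu'$. Suppose that some $x\notin Y$ is also mapped to $q$.

The word $v=s_{px}\,uu'\,s_{qp}$ has length at most $\ell$. By (17), and by (16) applied to $s_{px}u$,
$$\mu v(p)\ge\mu s_{px}(x)+\mu s_{px}(Y)\ge2-\beta .$$
This contradicts (16). ∎

### Step 4. Many classes that miss $X$

**Lemma 7.** For every nonempty $S\subseteq Q$, there are a word $u$ of length at most $Jn$ and a family $\mathcal Y$ of classes of $u$ such that:

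1. every $Y\in\mathcal Y$ is disjoint from $S$ and is the preimage of $p$ under a prefix of $u$;
2. $|\mathcal Y|+|S|-|Su|\ge J$.

*Proof.* Start with the empty word and the empty family. We perform $J$ rounds. Each round appends fewer than $n$ letters and increases $|\mathcal Y|+|S|-|Su|$.

Given $u$ and $\mathcal Y$, put $R=S\cup\bigcup\mathcal Y$. By Lemma 4 there is a word $v$ of length less than $n$ with $|Ru\cap pv^{-1}|\ne1$. By Lemma 6, every member of $\mathcal Y$ is a class of both $u$ and $uv$.

If $Ru\cap pv^{-1}$ is empty, then $p(uv)^{-1}$ is disjoint from $R$. It is a class of $uv$ by Lemma 6, and we add it to $\mathcal Y$.

Otherwise there are $x,x'\in R$ with $xu\ne x'u$ and $xuv=x'uv$. Neither lies in a member of $\mathcal Y$, because those sets are classes of both words. Hence $x,x'\in S$, and $|Suv|<|Su|$.

In either case, replace $u$ by $uv$. ∎

Apply Lemma 7 to $S=X$, choosing $u$ and $\mathcal Y$ as functions of $U$. By (13),
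$$\mathbb E|\mathcal Y|\ge J-O(G). \tag{18}$$
By (16) and property 1,
$$\mu s(Y)\ge1-\beta/2\qquad\text{for all }Y\in\mathcal Y\text{ and all words }s\text{ with }|s|\le n. \tag{19}$$

### Step 5. The contradiction

Take $m$ independent of $U$. For $Y\in\mathcal Y$, let $z_Y$ be the state to which $um$ maps $Y$, and put
$$\Phi=\sum_{Y\in\mathcal Y}w(z_Y).$$
The word $u$ maps the members of $\mathcal Y$ to distinct states. Applying (9) conditionally on $U$, and then (18), gives
$$\mathbb E\Phi\ge aJ-O(G)\ge\left(\tfrac\varepsilon4-o(1)\right)J. \tag{20}$$

We now show that $\mathbb E\Phi=o(J)$. Assign each $Y\in\mathcal Y$ to the first of the following four types that applies.

**Type A: $\mu um(z_Y)\ge1+\beta/2$.**

Suppose that exactly $k\ge1$ sets of this type are mapped to a state $z$. Then $\mu um(z)-1\ge k\beta/2$. For $k=1$ this is the definition of the type. For $k\ge2$ it follows from (19), since $k(1-\beta/2)-1\ge k\beta/2$.

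The number of sets of type A is therefore at most
$$\frac2\beta\sum_z(\mu um(z)-1)_+ .$$
By (14), their expected contribution to $\Phi$ is $O(G/\beta)$.

Two members of $\mathcal Y$ with the same image are both of type A, by (19). So the states $z_Y$ are distinct for all the remaining sets.

**Type B: $z_Y\notin Xum$.**

Since $Xum=QUum$, these sets contribute at most $w(Q\setminus QUum)$. By (8), their expected contribution is $O(G)$.

**Type C: $\mu m(z_Y)\ge3/2$.**

There are at most $2\sum_z(\mu m(z)-1)_+$ such sets. By (14), their expected contribution is $O(G)$.

**Type D: all other sets.**

For each such $Y$, choose a *partner* $x\in X$ with $xum=z_Y$. It exists because $Y$ is not of type B. Different sets have different partners, and $x\notin Y$. Since $Y$ is not of type A,
$$\mu(x)+\mu(Y)\le\mu um(z_Y)<1+\beta/2 .$$
By (19), $\mu(x)<\beta$.

Now condition on $U$ and fix $x\in X$. The word $v=s_{px}u$ is then fixed and has length at most $\ell$. Suppose that $m$ is such that $x$ is the partner of a set $Y$ of type D. Then (17) and (19) give
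$$\mu vm(z_Y)\ge\mu s_{px}(x)+\mu s_{px}(Y)\ge2-\beta\ge1.9 .$$
Since $Y$ is not of type C, we have $\mu m(z_Y)<1.5$. Hence
$$h\big(\mu vm(z_Y),\mu m(z_Y)\big)>\tfrac1{50}.$$

By (7), the conditional expected contribution to $\Phi$ of the set with partner $x$, counted as zero when there is none, is at most $100(\ell+2n)/t$. Sum this over the states $x\in X$ with $\mu(x)<\beta$ and use (15). The expected contribution of type D is $O(\beta n\ell/t)$.

Adding the four contributions and using (3), we get
$$\mathbb E\Phi=O\!\left(\frac G\beta+\frac{\beta n\ell}t\right)=o(J).$$
This contradicts (20). So some word of length at most $L=O(n^{14/5}\ln^3n)$ has rank at most $(\frac12+\varepsilon)n$. ∎

## 5. Proof of Theorem 2

Fix $0<\varepsilon<\frac12$ and put $k=\lfloor(\frac12+\varepsilon)n\rfloor$. Apply the word from Theorem 1, and then compress its image repeatedly using the Pin–Frankl bound. The second part has length at most
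$$\sum_{i=2}^{k}\binom{n-i+2}2=\binom{n+1}3-\binom{n-k+2}3=\frac{1-(\frac12-\varepsilon)^3}6\,n^3+O(n^2).$$
The first part has length $o(n^3)$.

Let $\mathfrak C(n)$ be the maximum reset threshold of a synchronizing automaton with $n$ states. We have shown that
$$\limsup_{n\to\infty}\frac{\mathfrak C(n)}{n^3}\le\frac{1-(\frac12-\varepsilon)^3}6 .$$
Letting $\varepsilon\to0$ gives $7/48$. ∎

## 6. Proof of Theorem 3

Let $\Pi$ be the set of permutation letters. The group they generate is finite and transitive. Hence any state can be mapped to any other by a word over $\Pi$ of length less than $n$. In particular, the automaton is strongly connected.

We show that the mass of every small set can be changed noticeably by a short word. Proposition 5 will then imply that the random word has few small classes. The first step is a ball-growth argument.

**Lemma 8.** Let $\alpha$ be a probability vector on $Q$, and let $|K|=d\ge1$. There are words $g,g'$ over $\Pi$, of length $O(nd^2\ln n)$, such that
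$$\alpha g(K)\le\frac{d+1/4}n,\qquad\alpha g'(K)\ge\frac{d-1/4}n .$$

*Proof.* Let $\mathcal B_i=\{Kg^{-1}:g\in\Pi^*,\ |g|\le i\}$. Its members all have size $d$, so $N_i=|\mathcal B_i|$ lies between $1$ and $n^d$. Let $N_i(q)$ be the number of members that contain $q$.

Given $q$ and $q'$, choose $g\in\Pi^*$ with $q'g=q$ and $|g|<n$. The map $B\mapsto Bg^{-1}$ is injective, so $N_i(q)\le N_{i+n}(q')$. Averaging this inequality over either of the two states gives
$$\frac dnN_{i-n}\le N_i(q)\le\frac dnN_{i+n}\qquad(i\ge n).$$

Since $N_i\le n^d$ for all $i$, there is an index $i\in\{n,3n,5n,\dots\}$ with $i=O(nd^2\ln n)$ and
$$N_{i+n}\le\Big(1+\frac1{4d}\Big)N_{i-n}.$$
A uniformly random $B\in\mathcal B_i$ then contains each state with probability between $(d-\frac14)/n$ and $(d+\frac14)/n$. The mean of $\alpha(B)$ lies in the same interval, which proves the lemma. ∎

**Lemma 9.** Let $1\le k<n$, and let $\alpha$ be a positive probability vector on $Q$. There is a distribution $\pi$ on words of length at most $\ell$, where $\ell=O(nk^2\ln n)$ depends only on $n$ and $k$, such that
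$$\mathbb E_{v\sim\pi}\,h\big(\alpha v(K),\alpha(K)\big)\ge\frac1{1024\,n^2k}\qquad\text{whenever }1\le|K|\le k .$$

*Proof.* Let $d=|K|$. By Lemma 4 there is a word $u$ of length less than $n$ with $|Ku^{-1}|\ne d$.

- If $|Ku^{-1}|>d$, apply Lemma 8 to $K$ and to a $(d+1)$-element subset of $Ku^{-1}$. This gives one preimage of $K$ of mass at most $(d+\frac14)/n$ and another of mass at least $(d+\frac34)/n$.
- If $|Ku^{-1}|<d$, apply Lemma 8 to $K$ and, unless it is empty, to $Ku^{-1}$. This gives one preimage of $K$ of mass at least $(d-\frac14)/n$ and another of mass at most $(d-\frac34)/n$.

All the words involved have length at most a suitable $\ell=O(nk^2\ln n)$. In both cases the square roots of the two masses differ by at least $1/(4\sqrt{n(k+1)})$. One of them differs from $\sqrt{\alpha(K)}$ by at least half this amount. Thus
$$\max_{|v|\le\ell}h\big(\alpha v(K),\alpha(K)\big)\ge\frac1{128\,nk}. \tag{21}$$

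To find one distribution that works for all $K$, we use an argument of Kiefer and Wolfowitz [11]. Write the vectors $x_v=\alpha v-\alpha$, for $|v|\le\ell$, as columns in a basis of their span. Let $\rho\le n$ be its dimension. Choose $\pi$ to maximize the determinant of $A=\mathbb E_\pi\,x_vx_v^{\mathsf T}$. Then $A$ is positive definite.

Moving $\pi$ towards the point mass at $v$ changes $\ln\det A$ at the rate $x_v^{\mathsf T}A^{-1}x_v-\rho$. By maximality, this rate is not positive. The Cauchy–Schwarz inequality now gives, for every linear functional $f$,
$$\max_{|v|\le\ell}f(x_v)^2\le n\,\mathbb E_\pi f(x_v)^2. \tag{22}$$

Fix $K$, and put $b=\alpha(K)$ and $F=\max_{|v|\le\ell}|x_v(K)|$. If $c\ge0$ and $|c-b|\le F$, then
$$\frac{(c-b)^2}{4(b+F)}\le h(c,b)\le\frac{2(c-b)^2}{b+|c-b|}\le\frac{2F^2}{b+F}.$$
Apply (22) with $f(x)=x(K)$. It follows that
$$\mathbb E_\pi\,h(\alpha v(K),b)\ge\frac{F^2}{4n(b+F)}\ge\frac1{8n}\max_{|v|\le\ell}h(\alpha v(K),b).$$
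Together with (21), this proves the lemma. ∎

*Proof of Theorem 3.* We may assume that $n$ is large. Put
$$k=\big\lceil(n/\ln^2n)^{1/5}\big\rceil,\qquad T=\big\lceil k^2(\ell+2n)\ln n\big\rceil,$$
with $\ell$ as in Lemma 9. Take $D$ and $\alpha$ from Proposition 5, and then take $\pi$ from Lemma 9.

Let $\sigma_i$ be the expected number of classes of $W_i$ that have size at most $k$. Averaging Proposition 5(c) over $v\sim\pi$ gives
$$\frac1{1024\,n^2k}\cdot\frac1T\sum_{i<2T}\sigma_i\le\frac{(\ell+2n)\ln n}{nT}\le\frac1{nk^2}.$$
So $\sigma_i\le512\,n/k$ for some $i<2T$. Any word has at most $n/k$ classes of size greater than $k$. Hence, for this $i$,
$$\mathbb E\operatorname{rk}(W_i)\le513\,n/k,\qquad\mathbb E|W_i|\le4nT=O(n^2k^4\ln^2n).$$

By the Pin–Frankl bound, the reset threshold is at most $|W|+n^2\operatorname{rk}(W)$ for every word $W$. Taking the expectation with $W=W_i$ bounds it by
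$$O\big(n^2k^4\ln^2n+n^3/k\big)=O\big(n^{14/5}\ln^{2/5}n\big).\qquad ∎$$

## 7. Concluding remark

Proposition 5 makes no assumption about rank. The threshold $n/2$ enters the proof of Theorem 1 only in Step 1, where it supplies singleton classes. At rank $\delta n$, for fixed $\delta>0$, there are still many classes of bounded size. The proof of Lemma 6, however, needs a single state of almost constant mass. Theorem 3 handles larger classes by means of the transitive group. Handling them in an arbitrary automaton is the step that this method lacks for a general bound $o(n^3)$.
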